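\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\ta}{\mathsf a}
\newcommand{\tb}{\mathsf b}
\newcommand{\hub}{\mathsf h}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks

\begin{document}
\title{The critical probability and the critical window of range-$R$ bond percolation in five dimensions}
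\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For range-$R$ bond percolation on $\Z^5$, mean-field theory fails in a window of relative width $R^{-10}$ around $p_c$. We locate $p_c$ to within a vanishing fraction of this width: the critical mean degree is $1+a(R)+(B_1\log R+B_2+o(1))R^{-10}$, where $a(R)$ is an explicit random walk sum. Inside the window, and in infinite volume, the percolation probability, the mean cluster size and the cluster itself have nondegenerate scaling limits. Close to the critical point the limit cluster differs from the super-Brownian one. The proof deforms the model into a continuum model and shows that the deformation can be traded for a change of $p$, uniformly across the phase transition.
\end{abstract}

\section{Introduction and the main results}

Let $R$ be a positive integer and let $|\cdot|$ be the supremum norm. In range-$R$ bond percolation on $\Z^d$, two sites with $0<|x-y|\le R$ are joined with probability $p$, independently over pairs. Each site has $V(R)=(2R+1)^d-1$ neighbours. Write $\cC$ for the cluster of the origin, and set
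\[
\theta_R(p)=\P_p(|\cC|=\infty),\qquad \chi_R(p)=\E_p|\cC|,\qquad p_c(R)=\inf\{p:\theta_R(p)>0\}.
\]

Penrose \cite{Pen} proved that $p_c(R)V(R)\to1$. For $d>6$, van der Hofstad and Sakai \cite{HS} found the next term, which has order $R^{-d}$, and they conjectured the same formula for $d=5,6$. For $d=2,3$ the correction has order $R^{1-d}$, by Frei and Perkins \cite{FP} and Hong \cite{H21}. For $d=4,5,6$, Hong \cite{H23} proved lower bounds of the conjectured order. He showed in \cite{H24} that, on the corresponding time scale, a continuous-time version of the associated epidemic converges to super-Brownian motion.

For $d<6$ there is a scale at which the comparison with a branching process must break down. A branching cluster that lives for $n$ generations has about $n^2$ sites, spread over a region of $R^dn^{d/2}$ sites. The branching picture predicts $R^dn^{d/2-3}$ such clusters in that region, and this number falls to one at $n=R^{2d/(6-d)}$. For $d=2,3$ this is the scale $R^{d-1}$ of \cite{FP,H21}; see also \cite{LPZ}. For $d=5$ it is $R^{10}$, far beyond the scale $R^5$ of \cite{H23,H24}. We treat $d=5$ at the scale $R^{10}$.

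From now on $d=5$. Let $J_R$ be the uniform distribution on $\{x\in\Z^5:|x|\le R\}$ and put
\[
a(R)=J_R^{*2}(0)+\sum_{n\ge3}\frac{n+1}{2}J_R^{*n}(0).
\]

\begin{theorem}\label{T1}
There are constants $B_1,B_2\in\R$ such that, as $R\to\infty$,
\[
p_c(R)V(R)=1+a(R)+\frac{B_1\log R+B_2+o(1)}{R^{10}}.
\]
\end{theorem}

The second theorem describes the phase transition at this precision. Put
\[
p_R(\lambda)=p_c(R)(1+\lambda R^{-10}),\qquad \mu_R=R^{-20}\sum_{x\in\cC}\delta_{x/R^6}.
\]
Let $\Phi$ be the set of Lipschitz functions on $\R^5$ that lie between two positive constants. At $p=p_R(\lambda)$, and for $\varphi\in\Phi$, define
\[
U_R(\lambda,\varphi)=R^{10}\,\E_p\big(1-e^{-\mu_R(\varphi)}\big),\qquad X_R(\lambda)=R^{-10}\chi_R(p),\qquad \Theta_R(\lambda)=R^{10}\theta_R(p).
\]

\begin{theorem}\label{T2}
The following hold as $R\to\infty$.
\begin{enumerate}
\item[(a)] For every $\lambda\in\R$ and $\varphi\in\Phi$, $U_R(\lambda,\varphi)$ has a limit in $(0,\infty)$.
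\item[(b)] For $\lambda<0$, $X_R(\lambda)\to X(\lambda)\in[1/|\lambda|,\infty)$. There is a nondecreasing $\Theta:(0,\infty)\to(0,\infty)$ such that $\Theta_R\to\Theta$ at every continuity point of $\Theta$.
\item[(c)] $|\lambda|X(\lambda)\to1$ as $\lambda\to-\infty$, and $\Theta(\lambda)/\lambda\to2$ as $\lambda\to+\infty$.
\item[(d)] For $\lambda<0$, the sum of $R^{10}$ independent copies of $\mu_R$ converges in law to a finite random measure $\Xi_\lambda$ on $\R^5$. If $\lambda$ is close enough to $0$, then $\Xi_\lambda$ is not the total occupation measure of a super-Brownian motion started from $\delta_0$ with branching rate $1$ and diffusion coefficient $1/3$, whatever its drift.
\end{enumerate}
\end{theorem}

\begin{remark}
(a) The limit of $R^5a(R)$ is the constant conjectured in \cite{HS}. The proof gives $B_1$ as a limit of random walk sums. The constant $B_2$ involves the critical points of a family of continuum models. We do not evaluate either constant, and we do not prove that $B_1\ne0$.

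(b) Parts (c) and (d) are the Ginzburg criterion: branching process asymptotics hold at both ends of the window and fail inside it. Such crossovers are predicted in the physics literature \cite{RK,PRV}. The closest rigorous analogue we know is the convergence of the Ising--Kac model on a three-dimensional torus to $\Phi^4_3$ \cite{GMW}, which also needs a second order renormalization. Here the volume is infinite and the window is centred at the true critical point.

(c) Nothing is claimed about the exponents of $X$ and $\Theta$ at $\lambda=0$.
\end{remark}

Several ingredients are borrowed. Trading one parameter for another through a differential inequality goes back to Aizenman and Grimmett \cite{AG}, and lowering a cutoff while adjusting the mass is the idea of Polchinski \cite{Pol}. Our identities at a site play the role of the Schwinger--Dyson equation in Brydges, Fr\"ohlich and Sokal \cite{BFS}. We also use the triangle argument of Aizenman and Newman \cite{AN}, and the entropy method of Dewan and Muirhead \cite{DM} as applied by Hutchcroft \cite{Hut}.

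\medskip\noindent{\bf Convention on constants and notation.} The letters $C,c,\delta$ denote positive constants that may change from line to line. They are absolute unless we say otherwise. We write $\hat\kappa$ for the Fourier transform of $\kappa$ on $\Z^5$, $\int$ for the normalized integral over $[-\pi,\pi]^5$, and $\la\kappa,f\ra=\sum_x\kappa(x)f(x)$.

\section{Proof of the main results}

\subsection{Site-bond models}

A probability distribution $J$ on $\Z^5$ is a \emph{kernel of range $r$} if it is invariant under the symmetries of the cube and, for a large absolute constant $C_0$,
\begin{equation}\label{kernel}
J(x)\le C_0r^{-5}e^{-|x|/r}\ \text{ for all }x,\qquad J(x)\ge C_0^{-1}r^{-5}\ \text{ for }|x|\le r/C_0 .
\end{equation}
Given $\rho\in(0,1]$ and $\beta>0$, let each site be occupied with probability $\rho$ and each edge $\{x,y\}$ be open with probability $1-e^{-\beta J(x-y)/\rho}$, all independently. Paths are self-avoiding. A path is open if its sites are occupied and its edges are open. Define $\theta(\beta)$ and $\chi(\beta)$ conditionally on the origin being occupied, and let $\beta_c=\inf\{\beta:\theta(\beta)>0\}$. Put
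\[
\eps=\frac1{\rho r^5},\qquad \Delta=\delta_0-J,\qquad G=\sum_{n\ge1}J^{*n},\qquad \Sigma=\frac{G*G(0)}{2\rho}+G(0).
\]
By Lemma \ref{Lwalk} below, $\Sigma\le C\eps$.

Add two \emph{terminals} $\ta,\tb$, and join each terminal $\mathsf t$ to each site $x$ with probability $1-e^{-h_{\mathsf t}(x)}$. The \emph{fields} $h=(h_\ta,h_\tb)$ are positive, $h_\ta$ is summable and $\inf h_\tb>0$. Let
\[
F=\P(\ta\lr\tb),\qquad S=\frac{d}{dt}F(e^th)\Big|_{t=0}.
\]
On $\{\ta\nlr\tb\}$ the size of the cluster of $\ta$ has an exponential tail. So $F$ is continuously differentiable and Russo's formula holds, as in \cite{AB}. Sending $h_\ta$ to zero, and then a constant $h_\tb$ to zero, recovers $\theta$ and $\chi$ from $F$.

Our estimates depend on a small parameter $v$. We always write
\[
u=v^{1.1},\qquad K=\lfloor v^{-0.95}\rfloor .
\]
With $v_*$ a small absolute constant, the standing hypothesis is
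\begin{equation}\tag{H}
\begin{gathered}
\eps\le v\le v_*,\qquad |\beta-1|\le v,\qquad \chi(\beta-20u)\le 2/u,\\
h_{\mathsf t}\le v^3,\qquad h_{\mathsf t}(x)\le e^{v|x-y|/r}h_{\mathsf t}(y)\quad(\mathsf t=\ta,\tb).
\end{gathered}
\end{equation}
It allows $\beta$ to be critical or slightly supercritical.

\begin{lemma}\label{Lchi}
(a) For $\beta<1$ we have $\chi\le1/(1-\beta)$. Under a smooth change of parameters with $\beta\le2$, we have $|\partial(1/\chi)|\le\sum_x|\partial(\beta J(x))|+3|\partial\rho|/\rho$.

(b) If $\eps\le v\le v_*$, $|\beta-1|\le2v$ and $\chi\le2/u$, then $\partial_\beta\chi\ge\chi^2/2$.
\end{lemma}

\subsection{From the lattice to the continuum}

For $1\le N\le R^{10}$ put $s=\log N$ and $m=R^{10}/N$. Define a site-bond model by
\begin{equation}\label{flow}
\rho=m^{-3},\qquad r=R\sqrt m,\qquad \hat J=\hat J_R\Big(1+\frac{m-1}{3}(1-\hat J_R)\Big)^{-3}.
\end{equation}
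Then $\eps=N^{-1/2}$. At $s=s_R:=\log R^{10}$ this is range-$R$ bond percolation with $p=1-\exp(-\beta/(2R+1)^5)$. Lowering $s$ removes sites and lengthens edges. Lemma \ref{Lflow} shows that $J$ is a kernel of range $r$. We parametrize $\beta$ and the fields by
\[
\beta=1+\Sigma+Z/N,\qquad h_{\mathsf t}(x)=N^{-2}\varphi_{\mathsf t}(x/R^6),
\]
and write $F=F_s(Z,\varphi)$.

Along this family we take $v=\Lambda\eps$, where $\Lambda$ does not depend on $s$ and exceeds a large absolute constant. Then $\Sigma\le v/2$. Call $\varphi=(\varphi_\ta,\varphi_\tb)$ \emph{admissible} if both functions are at most $\Lambda^4$ and have $\Lambda$-Lipschitz logarithms, $\varphi_\ta$ is integrable and $\inf\varphi_\tb>0$. The conditions on the fields in (H) then hold.

The next proposition is the main estimate of the paper.

\begin{proposition}\label{Pmain}
There are numbers $\zeta_T=\zeta_T(R,m)$, $T=1,2,\dots$, continuous in $m$ and with $|\zeta_T|\le CT^C$, that have the following property. If (H) holds, $|Z|\le10uN$ and $T\le v^{-\delta}$, then
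\begin{equation}\label{main}
|\partial_sF+\zeta_T\,\partial_ZF|\le CT^{-1/2}\big(\Lambda^2\partial_ZF+S\big).
\end{equation}
\end{proposition}

We may decrease $\delta$ so that $|\zeta_T|\le v^{-0.1}$ for these $T$.

\begin{lemma}\label{Lzeta}
For fixed $T$ and $m$, $\zeta_T(R,m)$ converges as $R\to\infty$. There are numbers $\zeta_T^*$ such that $|\zeta_T(R,m)-\zeta_T^*|\le CT^Cm^{-c}$ for $1\le m\le R^{10}$.
\end{lemma}

At the other end of the family lies a random connection model. Let $g$ be the probability density on $\R^5$ proportional to $e^{-\sqrt{18}\|x\|_2}$. Take a Poisson process of intensity $N^3$. Join two of its points with probability $1-\exp(-\beta N^{-1/2}g(\sqrt N(x-y)))$, and join a point $x$ to $\mathsf t$ with probability $1-\exp(-N^{-2}\varphi_{\mathsf t}(x))$. Write $F^N(\beta,\varphi)$, $\theta^N$, $\chi^N$ and $\beta_c^N$ for this model. Counting paths gives $\chi^N\le1/(1-\beta)$ for $\beta<1$. By Penrose \cite{Pen} (see also \cite{BJR}), as $N\to\infty$,
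\begin{equation}\label{penrose}
\beta_c^N\to1,\qquad \theta^N(\beta)\to\text{the survival probability of a Poisson}(\beta)\text{ branching process}.
\end{equation}

\begin{lemma}\label{Lend}
Fix $N$ and $\Lambda$ with $v\le v_*$. Suppose that at $s=\log N$ we have $\chi(1+\Sigma-10u)\le1/u$ for all large $R$. Then, as $R\to\infty$, uniformly in $|Z|\le9uN$ and in admissible $\varphi$,
\[
F^N(\beta-o(1),e^{-o(1)}\varphi)\le F_s(Z,\varphi)\le F^N(\beta+o(1),e^{o(1)}\varphi).
\]
\end{lemma}

We now assume these four statements and prove the theorems.

\subsection{Comparison of the two ends}

Fix a small $v_0$ and put $u_0=v_0^{1.1}$. Take $N_0$ so large that $\Lambda=v_0\sqrt{N_0}$ is large, $\Sigma\le u_0/2$ at $N=N_0$, and $\beta_c^{N_0}\le1+u_0/2$. Subscripts $0$ and $1$ refer to $N=N_0$ and to a later value $N_1$. Let $Z_c(s)$ and $Z_b(s)$ be the values of $Z$ at which $\beta=\beta_c$ and $\chi=1/u$, respectively.

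\medskip\noindent{\bf Step 1: (H) holds along the family.} At $s_0$ the assumption of Lemma \ref{Lend} follows from $\chi\le1/(1-\beta)$. Hence $\beta_c\to\beta_c^{N_0}$ there. For large $R$ this gives $|Z_c(s_0)|\le u_0N_0$ and $|Z_b(s_0)|\le2u_0N_0$.

As long as $|Z_b|\le3uN$, hypothesis (H) holds for all $|Z|\le10uN$. Where $\chi<\infty$ we may take infinitesimal fields in \eqref{main}, by dominated convergence and the BK inequality. Then $F$ is proportional to $\chi/N$ and $S=2F$, so
\[
|\partial_s\chi-\chi+\zeta_T\partial_Z\chi|\le CT^{-1/2}(\Lambda^2\partial_Z\chi+\chi).
\]
Take $T=\lfloor v^{-\delta}\rfloor$. Along $Z_b$ we have $\frac{d}{ds}\chi=0.55\chi$, because $u$ is proportional to $N^{-0.55}$. Also $\chi/\partial_Z\chi\le2uN$ by Lemma \ref{Lchi}(b). It follows that $|\dot Z_b|\le uN$. Since $\frac d{ds}(3uN)=1.35\,uN$, the bound $|Z_b|\le3uN$ persists up to $s_R$.

\medskip\noindent{\bf Step 2: integration.} Let $s_0\le s_1\le s_2\le s_R$, and let $T(s)\le v^{-\delta}$ be piecewise constant. Put
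\[
I=\int_{s_1}^{s_2}\zeta_{T(s)}\,ds,\qquad \mathcal E=C\int_{s_1}^{s_2}T(s)^{-1/2}ds .
\]
Follow the curves $\dot Z=\zeta_T\pm C\Lambda^2T^{-1/2}$, and multiply the fields at the rate $\pm CT^{-1/2}$. By \eqref{main}, $F$ increases for the upper sign and decreases for the lower sign. On these curves $|\dot Z|\le Cv^{1.9}N$, so a curve that starts in $|Z|\le5uN$ stays in $|Z|\le6uN$. Therefore, if $|Z|\le5u_1N_1$ and the fields remain admissible,
\[
F_{s_2}(Z+I-\Lambda^2\mathcal E,e^{-\mathcal E}\varphi)\le F_{s_1}(Z,\varphi)\le F_{s_2}(Z+I+\Lambda^2\mathcal E,e^{\mathcal E}\varphi).
\]
Sending the fields to zero, we find that $|Z_c|\le2uN$ throughout, and that
\begin{equation}\label{Zc}
|Z_c(s_2)-Z_c(s_1)-I|\le\Lambda^2\mathcal E .
\end{equation}

\medskip\noindent{\bf Step 3: the comparison.} By Step 1, Lemma \ref{Lend} applies at every fixed $N_1\ge N_0$. In particular $\beta_c\to\beta_c^{N_1}$ at $s_1$. Take $s_2=s_R$ and $T=\lfloor v^{-\delta}\rfloor$, so that $\mathcal E\le Cv_1^{\delta/2}$. At $s_R$ the value $p_R(\lambda)$ corresponds to $Z=Z_c+\lambda+o(1)$. Write $F_R(\lambda,\varphi)$ for $F$ at that value. For large $R$, all $|\lambda|\le u_1N_1$ and all admissible $\varphi\le\Lambda$, we obtain
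\begin{equation}\label{compare}
F^{N_1}\Big(\beta_c^{N_1}+\frac{\lambda-\Lambda^2\eta}{N_1},e^{-\eta}\varphi\Big)\le F_R(\lambda,\varphi)\le F^{N_1}\Big(\beta_c^{N_1}+\frac{\lambda+\Lambda^2\eta}{N_1},e^{\eta}\varphi\Big),
\end{equation}
where $\eta=Cv_1^{\delta/2}$.

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{T1}]
Fix $v_0$ and $N_0$. Constants may now depend on them. By \eqref{Zc}, $Z_c$ is locally Lipschitz, and for almost every $s$,
\begin{equation}\label{Zdot}
|\dot Z_c(s)-\zeta_T(R,m)|\le CT^{-1/2}\qquad\text{for all }T\le v^{-\delta}.
\end{equation}
Use this for two values $T<T'$, with $m$ close to $R^5$ and $R\to\infty$. Lemma \ref{Lzeta} gives $|\zeta_T^*-\zeta_{T'}^*|\le CT^{-1/2}$. So $\zeta_T^*$ has a limit $\zeta^*$, and $|\zeta_T^*-\zeta^*|\le CT^{-1/2}$. Choosing $T$ to be a small power of $m\wedge v^{-1}$ in \eqref{Zdot} now gives
\[
|\dot Z_c-\zeta^*|\le C(m^{-c}+N^{-c}).
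\]
By \eqref{Zdot} and Lemma \ref{Lzeta}, $\dot Z_c$ also converges as $R\to\infty$ for almost every fixed $m$. Write
\[
Z_c(s_R)-\zeta^*s_R=Z_c(s_1)-\zeta^*s_1+\int_1^{R^{10}/N_1}(\dot Z_c-\zeta^*)\frac{dm}{m}.
\]
The integral over $m\le R^5$ converges, by dominated convergence. The rest of the integral is $O(N_1^{-c})+o(1)$. The term $Z_c(s_1)$ converges, because at $s_1$ we have $\beta_c\to\beta_c^{N_1}$ and $\Sigma$ converges by Lemmas \ref{Lwalk} and \ref{Lflow}. Since $N_1$ is arbitrary, the left side converges. Thus at $s_R$,
\[
\beta_c=1+\Sigma+(10\zeta^*\log R+B+o(1))R^{-10}
\]
for some constant $B$.

Put $W=(2R+1)^5$. At $s_R$ we have $\Sigma=a(R)+3/(2W)$, and $W\Sigma$ converges. Expanding $p_cV=(W-1)(1-e^{-\beta_c/W})$ in powers of $1/W$ proves the theorem with $B_1=10\zeta^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
(a) and (b). Fix $A$ and $\eta_0>0$. Let $\varphi\in\Phi$ be at most $A$ and have an $A$-Lipschitz logarithm. In \eqref{compare} take $\varphi_\tb=\varphi$ and $\varphi_\ta=te^{-\Lambda|x|}$, divide by $t$, and let $t\to0$. The result compares the averages, against $e^{-\Lambda|x|}$, of the functional $U$ for the cluster of $x$. Multiplying $\varphi$ by $c\ge1$ multiplies $U$ by at most $c$. So the logarithm of $U$ is $A$-Lipschitz in $x$, and each normalized average is within a factor $1+O(A/\Lambda)$ of the value at $x=0$.

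Choose $N_0$ so that $\Lambda$ is large, and then choose $N_1$ large. Applying \eqref{compare} twice shows that for all large $R,R'$, uniformly in such $\varphi$ and in $|\lambda|\le A$,
\begin{equation}\label{cauchy}
U_R(\lambda,\varphi)\le e^{\eta_0}U_{R'}(\lambda+\eta_0,\varphi).
\end{equation}
Letting a constant $\varphi$ tend to zero gives the same inequality for $X_R$ and $\Theta_R$.

Fixing one of $R,R'$ shows that $U_R$, $X_R$ for $\lambda<0$, and $\Theta_R$ for $\lambda>0$ stay bounded and bounded away from zero. For $X_R$ we use that $\chi_{R'}<\infty$ below $p_c(R')$ \cite{AB}. Inequality \eqref{cauchy} then gives the claim about $\Theta$.

By Lemma \ref{Lchi}(a), the functions $1/X_R$ are uniformly Lipschitz and $X_R(\lambda)\ge(1-o(1))/|\lambda|$. Russo's formula and the BK inequality give
\[
\partial_\beta\P(0\lr\tb)\le\E\big(|\cC|e^{-h_\tb(\cC)}\big)\sup_x\P(x\lr\tb)\le\frac{\P(0\lr\tb)\sup_x\P(x\lr\tb)}{\inf h_\tb}.
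\]
So the functions $U_R(\cdot,\varphi)$ are also uniformly locally Lipschitz. Together with \eqref{cauchy}, this proves that $U_R$ and $X_R$ converge.

(c) Fix $v_0$ and apply \eqref{compare} with $N_1=N_0=|\lambda|/u_0$. Then $\Lambda^2\eta\le v_0^{0.9}|\lambda|$ for small $v_0$. As $|\lambda|\to\infty$, the continuum model is evaluated at $\beta=1\pm u_0(1+O(v_0^{0.9}))+o(1)$. Use $\chi^N\le1/(1-\beta)$ on the subcritical side and \eqref{penrose} on the supercritical side, and then let $v_0\to0$. The claims follow, since a Poisson$(1+x)$ branching process survives with probability $2x+O(x^2)$.

(d) The Laplace functional of the sum is $(1-U_RR^{-10})^{R^{10}}$, which converges on $\Phi$. The total mass has bounded mean. For $\varphi_k=1\wedge e^{|x|-k}$ and a fixed large $R'$, \eqref{cauchy} gives $\limsup_RU_R(\lambda,\varphi_k)\le CU_{R'}(\lambda/2,\varphi_k)$, and the right side tends to zero as $k\to\infty$. This proves tightness and hence convergence. The tree-graph bound $\E|\cC|^2\le\chi^3$ \cite{AN} gives $\E\,\Xi_\lambda(\R^5)=X(\lambda)$.

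Gladkov \cite[Theorem 1.1]{Gl} proved that bond percolation on any graph satisfies
\[
\P(x\lr y\lr z)^2\le8\,\P(x\lr y)\P(y\lr z)\P(z\lr x).
\]
Sum the square root of this inequality over a box of radius $2bR^6$, and use $\operatorname{tr}(B^3)\le(\operatorname{tr}B^2)^{3/2}$ for symmetric matrices $B$. This gives $R^{10}\E\,\mu_R([-b,b]^5)^2\le Cb^{5/2}X_R(\lambda)^{3/2}$.

Suppose that $\Xi_\lambda$ is the occupation measure in the statement. Its drift must be $-1/X$, where $X=X(\lambda)$. By Brownian scaling, the variance of $\Xi_\lambda([-\sqrt X,\sqrt X]^5)$ is $cX^3$. Fatou's lemma then gives $cX^3\le CX^{11/4}$. This is false for $\lambda$ close to $0$, since $X\ge1/|\lambda|$.
\end{proof}

It remains to prove Proposition \ref{Pmain} and Lemmas \ref{Lchi}, \ref{Lzeta} and \ref{Lend}. Section \ref{S3} proves Lemma \ref{Lchi}. Section \ref{S4} sets up an expansion for pivotal events and proves Lemma \ref{Lend}. Sections \ref{S5} and \ref{S6} evaluate the expansion to second order and prove Proposition \ref{Pmain}. Section \ref{S7} proves Lemma \ref{Lzeta}.

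\section{Bounds for random walks and open paths}\label{S3}

\begin{lemma}\label{Lwalk}
Let $J$ be a kernel of range $r$ and let $t\ge1$.

(a) $J^{*t}(x)\le Cr^{-5}t^{-5/2}e^{-c|x|/(r\sqrt t)}$ for all $x$, and $J^{*t}(x)\ge cr^{-5}t^{-5/2}$ for $|x|\le cr\sqrt t$.

(b) Let $\sigma\ge1$. Suppose that $\sum_x|\kappa(x)|e^{|x|/(2\sigma r)}\le A$ and $|\hat\kappa(k)|\le A(r|k|)^{2n}$. Then
\[
\sum_x|J^{*t}*\kappa(x)|\,e^{c_n|x|/(\sigma r\sqrt t)}\le C_nA\sigma^5t^{0.1-n}.
\]
\end{lemma}
\begin{proof}
By \eqref{kernel}, $|\hat J(k)|\le1-c(1\wedge r^2|k|^2)$ and $\int|\hat J|^2\le Cr^{-5}$. The same holds for exponential tilts of $J$ of strength at most $1/(2r)$. Fourier inversion and tilting give the upper bound in (a). For even $t$ we have
\[
J^{*t}(0)=\|J^{*t/2}\|_2^2\ge cr^{-5}t^{-5/2},\qquad J^{*t}(0)-J^{*t}(x)\le\int(2\wedge|k\cdot x|^2)|\hat J|^t .
\]
This gives the lower bound for large even $t$, and the other values of $t$ follow from \eqref{kernel}.

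In (b), Fourier inversion and part (a) bound $|J^{*t}*\kappa(x)|$ by
\[
C_nAr^{-5}t^{-5/2-n}\qquad\text{and by}\qquad CAr^{-5}t^{-5/2}e^{-c|x|/(\sigma r\sqrt t)}.
\]
Take a weighted geometric mean and sum over $x$.
\end{proof}

\begin{lemma}\label{Lflow}
The distribution $J$ in \eqref{flow} is a kernel of range $r$, and
\begin{equation}\label{lclt}
\sup_x|r^5J(x)-g(x/r)|\le Cm^{-c}\qquad(1\le m\le R^{10}).
\end{equation}
Moreover $\partial_sJ=\kappa_2*J$ with $\sum_x|\kappa_2(x)|e^{|x|/r}\le C$.
\end{lemma}
\begin{proof}
We have $J=\sum_{j\ge0}\binom{j+2}2(1-q)^3q^jJ_R^{*(j+1)}$, where $q=(m-1)/(m+2)\le e^{-1/m}$. Tilting gives $J_R^{*j}(x)\le CR^{-5}j^{-5/2}e^{j/(3m)-|x|/r}$. This bound and Lemma \ref{Lwalk}(a) for $J_R$ yield \eqref{kernel}.

Under these weights $j/m$ approaches a Gamma variable of shape $3$ and mean $1$, at a polynomial rate. The local central limit theorem for $J_R$ holds uniformly in $R$, and $1/R\le m^{-1/10}$. Hence $r^5J(r\,\cdot)$ approaches, at a polynomial rate, the mixture of Gaussians with Fourier transform $(1+\|k\|_2^2/18)^{-3}$. In five dimensions this mixture is $g$.

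Finally let $J'=\sum_j(1-q)q^jJ_R^{*j}$. Differentiating \eqref{flow} gives
\[
\kappa_2=m(\delta_0-J_R)*J'=\frac{3m}{m-1}(\delta_0-J').
\]
We have $\sum_xJ'(x)e^{|x|/r}\le C$. Use the first formula for $m\le2$ and the second for $m>2$.
\end{proof}

Let $\tau(x)$ be the probability that $0\lr x$, given that $0$ is occupied.

\begin{proof}[Proof of Lemma \ref{Lchi}]
Part (a) follows from $\tau\le\delta_0+\beta J*\tau$, Russo's formula and the BK inequality.

For (b), let $\cC_x$ be the cluster of $x$, which is empty if $x$ is vacant. Russo's formula gives
\[
\partial_\beta\chi=\rho^{-2}\sum_zJ(z)\,\E\big(|\cC_0||\cC_z|;\,0\nlr z\big).
\]
Let $\bar\cC$ consist of $\cC_0$ and the sites joined to it by an open edge. Given these two sets, the configuration off $\bar\cC$ is unconditioned. By the BK inequality, the mean size of the cluster of $z$ off $\bar\cC$ is at least $\rho\chi\,(1-\sum_{y\in\bar\cC}\tau(y-z))$. The tree-graph bound gives $\E(|\cC_0|;y\in\bar\cC)\le\chi\,\tau*\tau(y)$. Hence
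\[
\partial_\beta\chi\ge\chi^2\big(1-\rho^{-1}J*\tau^{*3}(0)\big).
\]
Now $\tau\le\sum_{n<K}\beta^nJ^{*n}+\beta^KJ^{*K}*\tau$ and $\beta^K\le2$. By Lemma \ref{Lwalk},
\[
\rho^{-1}J*\tau^{*3}(0)\le Cv\big(K^{1/2}+K^{-5/2}u^{-3}\big)\le Cv^{0.075}\le 1/2 .\qedhere
\]
\end{proof}

Put $\ell=\lceil1/u\rceil$, and define $\tau_\ell$ like $\tau$, using only paths of length at most $\ell$.

\begin{lemma}\label{Larm}
Assume (H). Then $\sum_x\tau_\ell(x)\le C/u$. Given that $0$ is occupied, the probability that it starts an open path of length at least $\ell/3$ is at most $Cv^{1.05}$.
\end{lemma}
\begin{proof}
Lower $\beta$ to $\beta-20u$ by deleting edges. A given open path of length at most $\ell$ survives with probability at least $c$. This proves the first claim.

Let $\beta'=\beta-v^{1.05}$. By Lemma \ref{Lchi}(b), $\chi(\beta')\le4v^{-1.05}$. Let $\mathcal B$ be the event that the long path exists. At $\beta'$, mark each edge with probability $t=1/(4\chi(\beta'))$. By the BK inequality, some open path from $0$ has $k$ marked edges with probability at most $2^{-k}$. On $\mathcal B$, a long path chosen independently of the marks has at least $t\ell/6$ marked edges with probability at least $1/2$. Therefore $\P_{\beta'}(\mathcal B)\le C\exp(-cv^{-0.05})$.

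Now reveal all sites, and then all edges that join the cluster of $0$ to an occupied site. By the chain rule, the relative entropy of this exploration at $\beta'$ with respect to $\beta$ is at most $C(\beta-\beta')^2$ times the mean number of open edges in the cluster at $\beta'$. That mean is at most $\beta'\chi(\beta')$, so the entropy is at most $Cv^{1.05}$. For $x\ge x'$, the relative entropy of a Bernoulli$(x')$ variable with respect to a Bernoulli$(x)$ variable is at least $(x-x')^2/(2x)$. Hence $\P_\beta(\mathcal B)\le2\P_{\beta'}(\mathcal B)+Cv^{1.05}$.
\end{proof}

\section{Moment bounds and the expansion at a site}\label{S4}

Throughout this section we assume (H).

\subsection{Hubs and legs}

Let $f=1\{\ta\lr\tb\}$. A \emph{hub} is an extra vertex, initially isolated. A \emph{leg} is an extra edge from a hub to a site, and it has no effect if the site is vacant. A \emph{link} is an extra edge from a hub to another hub or to a terminal. For an extra edge $e$ put $D_ef(\omega)=f(\omega+e)-f(\omega)$. These operators commute and satisfy $D_e^2=-D_e$. The \emph{averaged leg} of the hub $\hub$ with \emph{base point} $x$ is
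\[
L_\hub(x)=\rho^{-1}\sum_yJ(y-x)D_{\hub y}.
\]

For a product $\Pi$ of such operators, let $[\Pi]$ be $\rho\,\E(\Pi f)$, summed over all translates of $\Pi$ and averaged over the symmetries of the cube. Define $[\Pi]^y$ in the same way, with the site $y$ made vacant. The site $y$, and any factor $h_{\mathsf t}(y)$ inside the bracket, move together with $\Pi$.

For a product of $j$ averaged legs without links, write $P_\pi(x_1,\dots,x_j)$ for the bracket, where $\pi$ lists the number of legs at each hub. The bracket vanishes if some hub has just one leg. So the only types with $j\le4$ are $\pi=2,3,4,22$. In $P_{22}$ a semicolon separates the two hubs. A link between two hubs gives the bracket with those hubs merged, minus the bracket without the link. Set
\[
\cP(x)=\rho^{-2}[D_{\hub0}D_{\hub x}]\ge0,\qquad P_2(x):=P_2(0,x)=J*J*\cP(x),
\]
\[
M=\la J,\cP\ra=2\partial_\beta F,\qquad \bar M=M+v^{-2}S,\qquad S_0=\rho\sum_xh_\ta(x)h_\tb(x)\P(\ta\nlr\tb).
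\]
For a finite family $x$ of points put $\la x\ra=1+\operatorname{diam}(x)/r$. A single point $x$ is identified with the family $(0,x)$.

\begin{lemma}\label{Lmom}
Let $\Pi$ be a product of $k$ links and of $j$ averaged legs with base points $x_1,\dots,x_j$. The following bounds hold, up to a factor $2^k$, for both $[\,\cdot\,]$ and $[\,\cdot\,]^y$.

(a) If no link ends at a terminal and $j\le6$, then
\[
|[\Pi]|\le C\sum P_2(x_i-x_{i'})\,v^{\#\{\text{single legs}\}}\prod_{\text{pairs }\{l,l'\}}Q(x_l-x_{l'}),\qquad Q=\rho^{-1}\sum_{n=2}^{K+2}J^{*n}+v^{2.1}.
\]
The sum is over the ways to choose two legs $i,i'$ and to split the others into single legs and pairs, where the two legs of a pair belong to different hubs. If the base point of a single leg is averaged over $t\ge1$ further steps of $J$, its factor $v$ may be replaced by $vt^{-1/2}+v^{1.05}$.

(b) If no link ends at a terminal and $j\ge7$, then $|[\Pi]|\le C^j(1+j\eps)^jv^3\max P_2(x_i-x_{i'})$.

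(c) If links end at $\ta$ but not at $\tb$, then $|[h_\ta(y)\Pi]|\le C^j(1+j\eps)^je^{v\la x,y\ra}S$, with a further factor $v$ when $j\ge2$. The same holds with $\ta$ and $\tb$ exchanged. If links end at both terminals, then $|[h_\ta(y)h_\tb(y)\Pi]|\le C^j(1+j\eps)^jS_0$, with a further factor $v$ when $j\ge1$.
\end{lemma}

\begin{proof}
Fix the sites of the legs. The multiple difference of $f$ is at most $2^{j+k}$ in absolute value. It vanishes unless the following hold in the original configuration:
\begin{itemize}
\item $\ta\nlr\tb$;
\item each terminal without a link is connected to some leg;
\item each leg sits at an occupied site, which is connected to a terminal or to a leg of another hub.
\end{itemize}
We bound the probability of this event. Given everything else, the site $y$ is vacant or isolated with probability at least $c$; consider $\rho\le1/2$ and $\rho>1/2$ separately. So it is enough to treat $[\,\cdot\,]$.

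\emph{Choice of paths.} Fix an order on paths in which shorter paths come first. In cases (a) and (b), choose the first open path from a leg to $\ta$, and then the first open path from a leg to $\tb$. Call these the \emph{arms}, and call their legs used. The \emph{structure} consists of the terminals and the paths chosen so far. While an unused leg remains, choose the first open path of one of two kinds:
\begin{enumerate}
\item[(i)] a path from an unused leg that meets the structure only at its last vertex;
\item[(ii)] a path that avoids the structure and joins two unused legs of different hubs.
\end{enumerate}
Such a path exists by the third condition above. Length zero is allowed. The legs named in (i) or (ii) become used.

Suppose that a path of kind (i) and length $n$ ends at a site $z$. Let $\gamma$ be the chosen path that first contained $z$. Then $z$ is within $n$ steps along $\gamma$ of a leg at an end of $\gamma$. Otherwise the new path, continued along $\gamma$, would have been a shorter candidate when $\gamma$ was chosen. If $\gamma$ is of kind (ii), continue towards an end whose hub differs from that of the new leg. So only $C(n+1)$ sites can be the endpoint of such a path. Call them its \emph{targets}.

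\emph{Conditioning.} Take a union bound over the legs used at each step. Once these are specified, each chosen path is the first open path among those that start at the specified legs and, in case (i), end at a target or a terminal. This rule does not refer to the positions of later legs. The arms contribute at most $P_2(x_i-x_{i'})$. Given the paths chosen so far and $\ta\nlr\tb$, the remaining variables are conditioned on a decreasing event. By the Harris inequality, each later step costs at most its unconditional weight, computed with its target occupied.

\emph{Cost of a step.} Let a leg be averaged over $t+1$ steps, with $t\ge0$. The weight of an open path of length $n\le K$ from it to a given occupied site is at most
\[
\rho^{-1}\beta^n\sup J^{*(n+t+1)}\le C\eps(n+t+1)^{-5/2}.
\]
For paths with length in $(K,\ell]$, apply the BK inequality after $K$ steps. By Lemma \ref{Larm}, their total weight is at most $C\eps K^{-5/2}/u\le Cv^{2.2}$. Reaching a terminal within $\ell$ steps has weight at most $Cv^3/u$. A path longer than $\ell$ has weight at most $Cv^{1.05}$. So a step of kind (i) costs at most
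\[
C\eps\sum_{n\le K}(n+1)(n+t+1)^{-5/2}+C\ell v^{2.2}+Cv^{1.05}\le C\big(v(1+t)^{-1/2}+v^{1.05}\big).
\]
A path of kind (ii) longer than $\ell$ contains disjoint paths of length at least $\ell/3$ from its two ends. So a step of kind (ii) costs at most $CQ(x_l-x_{l'})\le Cv$. This proves (a).

For (b), stop three steps after the arms. This is possible because at least five legs are unused after the arms, and the legs involved can be specified in at most $j^8$ ways. By the target property with $n=0$, each remaining leg sits either off the structure or at the site of a used leg. Summing over the remaining legs one at a time costs at most $1+Cj\eps$ for each.

For (c), use only the arm to the terminal without a link, or no arm if both have links, and stop after one more step. The arm, weighted by $h_\ta(y)$, contributes at most $Ce^{v\la x,y\ra}S$.
\end{proof}

\subsection{The expansion}

Let $\circ$ be a new hub, and put
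\[
A_y=\exp\big(\beta L_\circ(y)+h_\ta(y)D_{\circ\ta}+h_\tb(y)D_{\circ\tb}\big).
\]
The operator $e^{tD_e}$ adds $e$ with probability $1-e^{-t}$. So $A_y$ gives $\circ$ the random edges of a site at $y$. Given $\Pi$, let $\tilde\Pi$ be obtained by replacing each averaged leg $L_{\hub_i}(x_i)$ by
\[
L_{\hub_i}(x_i)+\eps_iD_{\hub_i\circ},\qquad \eps_i=J(y-x_i)/\rho\le C\eps .
\]
Condition on whether $y$ is occupied and on which legs land on it. This gives two exact identities:
\begin{align}
\rho^{-1}[D_{\hub y}\Pi]&=[D_{\hub\circ}A_y\tilde\Pi]^y,\label{SD}\\
[\Pi]^y&=[\Pi]-\rho\,[A_y\tilde\Pi-\Pi]^y.\label{restore}
\end{align}
We expand the right sides in powers of the operators. The series converge absolutely by Lemma \ref{Lmom}. Products in which $\circ$ has at most one edge vanish or cancel.

First apply \eqref{SD} to $S=\sum_{\mathsf t}\rho^{-1}[h_{\mathsf t}(0)D_{\mathsf t0}]$, with the terminal in the role of $\hub$. By \eqref{restore} and Lemma \ref{Lmom}(c), the products with one new leg give $\beta S+O(v(S+S_0))$. Those with one link to the other terminal give at least $2S_0$. All the others give $O(v(S+S_0))$. Since $|\beta-1|\le v$, we conclude that
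\begin{equation}\label{S0}
S_0\le CvS .
\end{equation}

By a \emph{term} we mean a bracket with $j$ averaged legs and no link to a terminal, multiplied by $k$ factors $\eps_i$. Its \emph{degree} is $k+j/2$. It vanishes if $j\le1$. By Lemma \ref{Lmom}, a term of degree $D\le3$ is at most $Cv^{\lceil D\rceil-1}\max P_2$, and terms of higher degree are $O(v^3\max P_2)$. Here the maximum is over differences of base points.

\begin{lemma}\label{Lexp}
Let $\pi$ be a type with $2\le j\le6$ legs. Then
\begin{equation}\label{step}
\rho^{-1}\big[D_{\hub_1y}L_{\hub_2}(x_2)\cdots L_{\hub_j}(x_j)\big]=\beta P_\pi(y,x_2,\dots,x_j)+\cR_\pi(y,x_2,\dots,x_j).
\end{equation}
Here $\cR_\pi$ is a finite combination of terms without superscripts, of degrees between $j/2$ and $3$, plus an error. The coefficients are fixed polynomials in $\rho$ and $\beta$, and all new legs are based at $y$. The terms of degree $j/2$ and $(j+1)/2$ come directly from \eqref{SD}. For $j\ge3$ the error is $O(v^3\max P_2+ve^{v\la x,y\ra}S)$. For $j=2$ it is $S+O(v^3\max P_2+v\la x,y\ra e^{v\la x,y\ra}S)$.
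\end{lemma}
\begin{proof}
In \eqref{SD}, a product with $n$ new legs and $k$ factors $\eps_i$ has degree $(j-1+n+k)/2$, and we need $n+k\ge1$. The case $n=1$, $k=0$ gives $\beta P_\pi$ with a superscript. In \eqref{restore} we need $n+k\ge2$, so each correction raises the degree by at least one. Finitely many uses of \eqref{restore} therefore remove all superscripts in degrees up to $3$.

Products with links to terminals are bounded by Lemma \ref{Lmom}(c) and \eqref{S0}. All of them gain a factor $v$, except when $j=2$ and $\circ$ receives a single link to a terminal and nothing else. By \eqref{restore} and the regularity of the fields, those products add up to $S$ within the stated error.
\end{proof}

We record the terms of degree at most $2$. Dots stand for terms of higher degree and for errors. Identity \eqref{restore} gives
\begin{align}
\mathcal T(x,x')&:=[L_\hub(x)L_\hub(x')]-[L_\hub(x)L_\hub(x')]^0\nonumber\\
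&=\tfrac12\rho\beta^2P_{22}(x,x';0,0)+\beta J(x)P_2(x')+\beta J(x')P_2(x)+\cdots.\label{Tterm}
\end{align}
Using $D_{\hub\circ}^2=-D_{\hub\circ}$ in \eqref{SD}, we find that $\cR_4$ has no term of degree $2$, and that
\begin{align}
\cR_2(0,x)&=S+\tfrac12\beta^2P_3(0,0,x)+\tfrac16\beta^3P_4(0,0,0,x)-\beta\mathcal T(0,x)+\cdots,\label{R2}\\
\cR_3(0,x,x')&=\tfrac12\beta^2\big(P_4(0,0,x,x')-P_{22}(0,0;x,x')\big)\nonumber\\
&\qquad-\beta\rho^{-1}\big(J(x)P_2(x')+J(x')P_2(x)\big)+\cdots,\label{R3}\\
\cR_{22}(0,x;x',x'')&=\rho^{-1}\big(J(x')P_2(x-x'')+J(x'')P_2(x-x')\big)+\cdots.\label{R22}
\end{align}
We call the two displayed terms of \eqref{R22} \emph{contractions}. Put
\begin{equation}\label{Ydef}
Y:=\Delta*J*\cP=J*\cP-P_2=(\beta-1)P_2+\cR_2(0,\cdot).
\end{equation}

\begin{lemma}\label{Lharnack}
There is an absolute constant $C_1$ such that, with $w(x)=\exp(C_1\sqrt v\,\la x\ra)$,
\[
\cP\le Cw\bar M,\qquad P_2\le Cw\bar M,\qquad |Y|+|\Delta*P_2|\le Cvw\bar M .
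\]
\end{lemma}
\begin{proof}
Let $e(x)=e^{2v\la x\ra}$. Lemmas \ref{Lmom} and \ref{Lexp} give
\[
|Y(x)|\le Cv\big(P_2(0)+P_2(x)\big)+Ce(x)S .
\]
Since $Y(0)=M-P_2(0)$, we get $P_2(0)\le C\bar M$. Since $\Delta*P_2=J*Y$, we get $|\Delta*P_2|\le Cv(J*P_2+e\bar M)$. Iterating, for $t\le1/v$,
\[
J^{*t}*P_2\le C(P_2+e\bar M),\qquad P_2\le C(J^{*t}*P_2+e\bar M).
\]

Use the first inequality with $t=\lfloor1/v\rfloor$, together with the lower bound in Lemma \ref{Lwalk}(a). It shows that the average of $P_2$ over a cube of side $crv^{-1/2}$ is at most $C(P_2(x)+e(x)\bar M)$, for every $x$ in that cube or in an adjacent one. Chaining from the origin bounds all these averages by $Cw\bar M$, for a suitable $C_1$. The second inequality with $t=\lfloor c'/v\rfloor$ and $c'$ small, together with the upper bound in Lemma \ref{Lwalk}(a), then gives $P_2\le Cw\bar M$. The bounds on $Y$ and $\Delta*P_2$ follow.

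Finally, a union bound over the first edge of each arm gives $\cP\le\beta^2P_2+CeS$.
\end{proof}

Since $vK\to0$, for $t\le CK$ the function $wJ^{*t}$ satisfies the upper bound of Lemma \ref{Lwalk}(a). So the weight $w$ does not affect the random walk sums below.

\subsection{Proof of Lemma \ref{Lend}}

As $R\to\infty$ with $N$ fixed, we have $\rho\to0$ and $r\to\infty$. Let $\tilde J$ be $g(\cdot/r)$, normalized on $\Z^5$, and let $\rho'=\rho(1\pm\eta_R)$ with $\eta_R=C(\rho+1/r)$.

First interpolate linearly from $(\rho,J)$ to $(\rho',\tilde J)$. By \eqref{kernel} and \eqref{lclt}, $\sum_x|J-\tilde J|\,w=o(1)$. By Lemma \ref{Lchi}(a), hypothesis (H) holds along the way. At fixed edge probabilities, Russo's formula reads $\rho\partial_\rho F=[A_0-1]^0$, and this is $O(\bar M)$ by Lemmas \ref{Lmom} and \ref{Lharnack}. A change $\dot J$ of the kernel contributes $\frac\beta2\la\dot J,\cP\ra$. So the derivative of $F$ along the interpolation is $o(1)(\partial_\beta F+S)$. It can be absorbed by changing $\beta$ and the logarithm of the fields by $o(1)$.

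It remains to compare the continuum model, in lattice units, with the lattice model that has the same edge probabilities and site probability $\rho'$. Take as vertex set the union of a Poisson process of intensity $t\rho$ and the lattice sites, each kept with probability $(1-t)\rho'$. Restrict it to a large union of unit cubes. Adding a vertex at $y\in\R^5$ increases $F$ by
\[
\mathcal A(y)=\E\big((1-e^{-W_\ta(y)})(1-e^{-W_\tb(y)});\ \ta\nlr\tb\big),
\]
where $W_{\mathsf t}(y)$ is the total intensity of the edges from $y$ to the cluster of $\mathsf t$. The logarithms of $g(\cdot/r)$ and of the fields are $(C/r)$-Lipschitz, so the same holds for $\log\mathcal A$.

Let $\mathcal A^x$ be the same quantity at a site $x$ that is made vacant. Doubling both intensities multiplies it by at most $4$. Hence $(1-\rho')\mathcal A^x\le\mathcal A(x)\le(1+4\rho')\mathcal A^x$. Therefore
\[
\partial_tF=\rho\int_{\text{box}}\mathcal A(y)\,dy-\rho'\sum_x\mathcal A^x
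\]
has the sign of $\rho-\rho'$. Let the box increase to $\R^5$. The two choices of sign give the two inequalities of the lemma.\qed

\section{Convergence of the collision terms}\label{S5}

In this section and the next we assume (H) and $|\beta-1-\Sigma|\le10u$. For a function $\mathcal X$ of base points, write $\mathcal X=\cO(\alpha)$ if
\[
|\mathcal X(x)|\le C\alpha\la x\ra^Cw(x)\bar M .
\]
Averaging base points over $t\le K$ steps of $J$ changes $\alpha$ by a factor of at most $Ct^C$.

Averaging \eqref{step} over $y$ moves one base point by a step of $J$. Move the $j$ base points in cyclic order, and let $x^{(n)}$ be their positions after $n$ moves. For $t\le K$ this gives
\begin{equation}\label{duhamel}
P_\pi(x)=\beta^{jt}\,\E P_\pi(x^{(jt)})+\sum_{n<jt}\beta^n\,\E\cR_\pi(x^{(n+1)}),
\end{equation}
where the point just moved plays the role of $y$. If one leg of a pair has made $t$ independent steps, the mean of $Q$ is at most $C(vt^{-3/2}+v^{2.1})$. So Lemmas \ref{Lmom}(a) and \ref{Lharnack} give
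\begin{equation}\label{tail}
|\E P_\pi(x^{(jt)})|\le Cw(x)\bar M\times
\begin{cases}
vt^{-1/2}+v^{1.05},&j=3,\\
vt^{-3/2}+v^2t^{-1/2}+v^{2.05},&j=4,\\
v^2t^{-3/2}+v^3,&j=5,6.
\end{cases}
\end{equation}

\subsection{First order}

\begin{lemma}\label{Lpoisson}
Let $W$ be invariant under the symmetries of the cube, with $|W|\le Cw\bar M$ and $|\Delta*W|\le Cvw\bar M$. Then $W-W(0)=\cO(v)$. If also $\Delta*W=\cO(v^{1+\delta})$, then $W-W(0)=\cO(v^{1+\delta'})$ for some $\delta'>0$.
\end{lemma}
\begin{proof}
We may assume that $\sigma:=\la x\ra\le v^{-0.01}$, since otherwise the factor $\la x\ra^C$ makes the claims trivial. Let $\nu$ be the uniform measure on the orbit of $x$ under the symmetries of the cube, and put
\[
\alpha=\frac{\|x\|_2^2}{\sum_z\|z\|_2^2J(z)},\qquad \kappa=\nu-\delta_0+\alpha\Delta .
\]
By symmetry, all moments of $\kappa$ of order at most $3$ vanish. So Lemma \ref{Lwalk}(b) applies with $n=2$ and $A=C\sigma^4$, and for $t\le K$ its weight dominates $w$. Now
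\[
W(x)-W(0)=-\alpha\,\Delta*W(0)+\sum_{t<K}\la J^{*t}*\kappa,\Delta*W\ra+\la J^{*K}*\kappa,W\ra .
\]
The $t$-th summand is at most $C\sigma^9(1+t)^{-1.9}v\bar M$, and the last term is at most $C\sigma^9v^{1.8}\bar M$. This proves the first claim. For the second, use the stronger assumption in the first term and in the summands with $t$ below a small negative power of $v$.
\end{proof}

Define
\begin{gather*}
\Gamma=\rho^{-1}(G-J),\qquad q_{22}(x_1,x_2;x_3,x_4)=\sum_{k\le2<l}\Gamma(x_k-x_l),\\
q_3(x_1,x_2,x_3)=-\rho^{-1}\sum_{k<l}G*G(x_k-x_l),\qquad q_Y=-\rho^{-1}G*G-G,\\
q_2(x)=-q_Y(0)+\sum_{t\ge1}\big(J^{*t}*q_Y(x)-J^{*t}*q_Y(0)\big).
\end{gather*}
By Fourier inversion the last series converges, $|q_2|\le C\eps\la x\ra^2$, and $\Delta*q_2=J*q_Y$.

\begin{lemma}\label{Lfirst}
Up to errors $\cO(v^{1+\delta})$,
\[
P_4=0,\quad P_{22}=q_{22}M,\quad P_3=q_3M,\quad Y=q_YM,\quad P_2=(1+q_2)M .
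\]
\end{lemma}
\begin{proof}
Lemmas \ref{Lharnack} and \ref{Lpoisson}, with $P_2(0)=M-Y(0)$, give
\begin{equation}\label{P2crude}
P_2=M+\cO(v).
\end{equation}
Terms of degree at least $5/2$ are $\cO(v^2)$. In \eqref{duhamel} we take $t$ to be a small negative power of $v$, chosen smaller at each stage, and we bound the first term by \eqref{tail}.

For $j=4$ only the contractions remain. A pair of legs $k,l$ of different hubs contributes $\rho^{-1}J^{*n}(x_k-x_l)M$ once for each $2\le n\le2t+1$. This proves the first two formulas.

Insert them in \eqref{R3}. Since $\Gamma+J/\rho=G/\rho$, we get
\begin{equation}\label{R3first}
\cR_3(0,x,x')=-\rho^{-1}(G(x)+G(x'))M+\cO(v^{1+\delta}).
\end{equation}
Summing over the moves in \eqref{duhamel} gives the formula for $P_3$. In the same way, \eqref{Tterm} gives
\begin{equation}\label{Tfirst}
\mathcal T(x,x')=(G(x)+G(x'))M+\cO(v^{1+\delta}).
\end{equation}

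By \eqref{R2} and \eqref{Ydef}, up to $\cO(v^{1+\delta})$,
\[
Y(x)=\big(\Sigma+\tfrac12q_3(0,0,x)-G(0)-G(x)\big)M=q_Y(x)M .
\]
Finally apply Lemma \ref{Lpoisson} to $W=P_2-(1+q_2)M$. Here $\Delta*W=J*(Y-q_YM)$ and $W(0)=q_Y(0)M-Y(0)$.
\end{proof}

\subsection{Second order}

The \emph{one-loop functions} are $J/\rho$, $\Gamma$, $G*G/\rho$, $q_2$ and the constant $\Sigma$. A \emph{two-loop expression of complexity $T$} is a linear combination of quantities
\begin{equation}\label{twoloop}
\rho^k\,\E\big(q(\xi)q'(\xi')\big),\qquad k\ge0,
\end{equation}
with $\sum|\text{coefficients}|\le CT^C$. Here $q,q'$ are one-loop functions. The arguments $\xi,\xi'$ are differences of points reached from the base points by a forest of at most $CT^C$ independent steps of $J$. The coefficients, the exponents $k$ and the forests may depend on $T$, but not on the model.

We say that $\mathcal X$ is \emph{of second order} if, for every $T\le v^{-\delta}$, there is such an expression $d_T$ with
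\[
\mathcal X=d_TM+\cO(v^2T^{-1/2}).
\]
We write $\mathcal X\doteq\mathcal X'$ if $\mathcal X-\mathcal X'$ is of second order. Anything that is $\cO(v^{2+\delta})$ is of second order. So is $(\beta-1)^2M$, and so is $\beta-1$ times any of $P_3,P_4,P_{22},Y$, by Lemma \ref{Lfirst} and because $\beta-1=\Sigma+O(u)$.

\begin{lemma}\label{Lsecond}
Every term of degree at least $5/2$ is of second order. Moreover,
\[
\eps_iP_2\doteq\eps_iM,\qquad P_4\doteq0,\qquad P_{22}\doteq q_{22}M .
\]
\end{lemma}
\begin{proof}
By Lemma \ref{Lfirst}, $\eps_i(P_2-M)$, $\eps_iP_3$, $\eps_iP_4$, $\eps_iP_{22}$ and $\eps_i\eps_kP_2$ are of second order. Terms of degree above $3$ are $\cO(v^3)$.

For $j=6$, and then for $j=5$, use \eqref{duhamel} with $t=T$. The first term is controlled by \eqref{tail}. Every term of $\cR_\pi$ is already known to be of second order. Approximate it with a large power of $T$ in place of $T$, which absorbs the loss from summing and averaging.

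For $j=4$ we must go further, because the first term of \eqref{duhamel} has size $vt^{-3/2}$. Take $t=K$, so that this term is $\cO(v^{2.05})$. The errors in Lemma \ref{Lexp} add up to $\cO(Kv^3)=\cO(v^{2.05})$.

\emph{Contractions.} At move $n$, a contraction has the form
\[
\rho^{-1}J^{*n_1}(x_k-x_l)\cdot\beta^nJ^{*n_2}*P_2(x_{k'}-x_{l'}),\qquad n/4\le n_1,\quad n_2\le n .
\]
By Lemma \ref{Lharnack} and \eqref{P2crude}, the second factor is $M+\cO(v(1+n))$ for all $n<4K$. The leading parts add up to $q_{22}M+\cO(vK^{-3/2})$. The corrections with $n\ge4T$ add up to
\[
\cO\Big(v^2\sum_{n\ge4T}n^{-3/2}\Big)=\cO(v^2T^{-1/2}).
\]
For $n<4T$, Lemma \ref{Lfirst} shows that the second factor is $(1+n\Sigma+J^{*n_2}*q_2)M+\cO(v^{1+\delta}T^C)$. So these corrections form a two-loop expression, up to a permitted error.

\emph{Other terms.} For $n<4T$, treat them as for $j=5$. For $n\ge4T$, we claim that each has mean at most $C(v^2n^{-3/2}+v^3)w(x)\bar M$. The sum of these bounds is $\cO(v^2T^{-1/2}+Kv^3)$, so the claim completes the proof.

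Call the three legs that are not being moved \emph{far}. Each has made about $n/4$ independent steps. If a far leg is replaced by a factor $\eps_i$, that factor has mean at most $C\eps n^{-5/2}$, and the rest of the term is at most $Cv\max P_2$. Otherwise all far legs remain, and there are three possibilities.
\begin{itemize}
\item One leg is based at $y$, and there is one factor $\eps_i$. Any pair in Lemma \ref{Lmom}(a) contains a far leg, and two single legs cost $v^2$.
\item Two legs are based at $y$. The term has degree $5/2$, so it comes directly from \eqref{SD}, and both legs belong to $\circ$. Again any pair contains a far leg. Three single legs cost $v^3$.
\item Three legs are based at $y$. If there are two pairs, one of them contains a far leg. All other choices cost $v^3$.
\end{itemize}
A pair that contains a far leg costs $C(vn^{-3/2}+v^{2.1})$ on average. In each case it comes with a further factor $v$. This proves the claim.
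\end{proof}

By Lemma \ref{Lsecond}, equations \eqref{R3first} and \eqref{Tfirst} hold with $\doteq$. Consequently
\begin{gather}
Y(x)\doteq(\beta-1)P_2(x)+\tfrac12\beta^2P_3(0,0,x)+S-(G(0)+G(x))M,\label{Ysecond}\\
\sum_y\Delta(x-y)P_3(0,0,y)\doteq-2\rho^{-1}J*G(x)\,M .\nonumber
\end{gather}
Apply $\Delta$ to \eqref{Ysecond}. We have $\Delta*G=J$, and $(\beta-1)\Delta*P_2=(\beta-1)J*Y\doteq0$. Therefore
\begin{equation}\label{DY}
\Delta*Y\doteq-(\rho^{-1}J*G+J)M .
\end{equation}

\section{Proof of Proposition \ref{Pmain}}\label{S6}

We first differentiate at fixed $\beta$. The edge intensities are $\beta J/\rho$, and we have $\partial_s\rho=3\rho$ and $\partial_sh=-2h$. Russo's formula gives
\begin{equation}\label{russo}
\partial_sF=3[A_0-1]^0+\tfrac12\beta\la\partial_sJ-3J,\cP\ra-2S .
\end{equation}
Expand $A_0$ as in Lemma \ref{Lexp}. By \eqref{S0}, \eqref{Tfirst} and Lemma \ref{Lsecond},
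\[
[A_0-1]^0\doteq\tfrac12\beta^2P_2(0)+\tfrac16\beta^3P_3(0,0,0)+S-G(0)M .
\]
Equation \eqref{Ysecond} at $x=0$ gives
\[
\tfrac12\beta^2P_3(0,0,0)\doteq M-\beta P_2(0)-S+2G(0)M .
\]
Use this to eliminate $P_3$ from \eqref{russo}. The terms in $S$ cancel, since $(\beta-1)S=\cO(v^3)$. With $\kappa_0=\partial_sJ+J*J-J$ we are left with
\begin{align}
\partial_sF&\doteq\tfrac12\beta\la\kappa_0,\cP\ra+\tfrac12(\beta^2-\beta)P_2(0)-G(0)M\nonumber\\
&\doteq\tfrac12\beta\la\kappa_0,\cP\ra+\tfrac12(\beta-1)M-G(0)M .\label{reduced}
\end{align}

The family \eqref{flow} was chosen so that $\kappa_0$ is divisible by $\Delta*\Delta$. By Lemma \ref{Lflow}, $\kappa_0=J*\kappa_1$ with $\kappa_1=\kappa_2-\Delta$. Put $z=m(1-\hat J_R)\le C(r|k|)^2$ and $b=(m-1)/(3m)$. Then
\[
\hat\kappa_2=\frac z{1+bz},\qquad \hat\Delta=1-\frac{1-z/m}{(1+bz)^3}.
\]
Both are analytic in $z$ near $0$, uniformly in $m$, and both equal $z+O(z^2)$. So for every $n$ we can write
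\[
\kappa_1=\sum_{i=2}^{n-1}\alpha_i\Delta^{*i}+\kappa',\qquad |\alpha_i|\le C_n,\quad |\hat\kappa'(k)|\le C_n(r|k|)^{2n}.
\]
Define
\[
\psi_t=\sum_{i=2}^{n-1}\alpha_i\Delta^{*(i-2)}+\sum_{i<t}(i+1)J^{*i}*\kappa',\qquad \psi=\lim_{t\to\infty}\psi_t .
\]
Then $\hat\psi=\hat\kappa_1/\hat\Delta^2$, and
\[
\kappa_1=\Delta*\Delta*\psi_K+J^{*K}*(\delta_0+K\Delta)*\kappa' .
\]

Take $n$ large and apply Lemma \ref{Lwalk}(b). The last term has $w$-weighted total variation $O(v^3)$. For the polynomial weights that we need,
\[
\sum_x|\psi_K(x)|\la x\ra^Cw(x)\le C,\qquad \sum_x|\psi(x)-\psi_K(x)|\la x\ra^C\le Cv^4 .
\]
Since $\Delta*J*\cP=Y$, equation \eqref{DY} now gives
\begin{equation}\label{kappa}
\la\kappa_0,\cP\ra=\la\psi_K,\Delta*Y\ra+O(v^3\bar M)=-M\int\frac{\hat\kappa_0}{\hat\Delta^2}\Big(\frac{\hat G}\rho+1\Big)+\la\psi,d_T\ra M+O(v^2T^{-1/2}\bar M),
\end{equation}
where $d_T$ is a two-loop expression of complexity $T$.

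The integral can be identified. We have $\hat G=\hat J/\hat\Delta$ and $\Sigma=\int(\hat G^2/(2\rho)+\hat G)$. Also $\partial_s\hat G=\hat\kappa_0/\hat\Delta^2+\hat G$ and $\partial_s\rho=3\rho$. Therefore
\[
\partial_s\Sigma+\Sigma=\int\frac{\hat\kappa_0}{\hat\Delta^2}\Big(\frac{\hat G}\rho+1\Big)+2G(0).
\]
Insert \eqref{kappa} in \eqref{reduced}, and recall that $M=2\partial_\beta F$. Replacing the factor $\beta$ in front of $\la\kappa_0,\cP\ra$ by $1$ adds a term of the form $\la\psi,d_T\ra M$, up to a permitted error. We obtain
\begin{equation}\label{final}
\partial_sF=\big(\beta-1-\partial_s\Sigma-\Sigma-\eps^2\zeta_T\big)\partial_\beta F+O\big(T^{-1/2}(v^2\partial_\beta F+S)\big),
\end{equation}
where
\begin{equation}\label{zetadef}
\eps^2\zeta_T=d_T'+\la\psi,d_T''\ra .
\end{equation}
Here $d_T'$ and $d_T''$ are two-loop expressions of complexity $T$, with base points $0$ and $(0,x)$ respectively. So $\zeta_T$ depends only on $T,R,m$, is continuous in $m$, and satisfies $|\zeta_T|\le CT^C$.

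Differentiating at fixed $Z$ adds $(\partial_s\Sigma-Z/N)\partial_\beta F$ to \eqref{final}. Since $\eps^2=1/N$ and $\partial_\beta=N\partial_Z$, the result is \eqref{main}.\qed

\section{Convergence of the constant}\label{S7}

We prove Lemma \ref{Lzeta}. By \eqref{zetadef}, it is enough to treat one quantity \eqref{twoloop}, divided by $\eps^2$ and possibly summed against $\psi$. Each one-loop function is a series in convolution powers of $J$. By Lemma \ref{Lwalk} and, for $q_2$, Fourier inversion, cutting the series after $n$ terms changes it by at most $C\eps n^{-1/2}\la x\ra^2$, uniformly in the model.

\emph{Fixed $m$.} Both $\hat J$ and $\hat\psi$ are rational functions of $\hat J_R$ whose coefficients depend only on $m$. They have no poles in the closed unit disc. Indeed, $1-\hat J$ vanishes there only at $\hat J_R=1$, and that zero cancels in $\hat\psi$. So $J$ and $\psi$ are power series in $J_R$ with exponentially decaying coefficients that do not depend on $R$.

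Our quantity is therefore a series, convergent uniformly in $R$, of terms $R^{10}\,\E(J_R^{*i}(\xi)J_R^{*i'}(\xi'))$ with $i,i'\ge1$. Here $\xi,\xi'$ are signed sums of finitely many independent steps of law $J_R$. After dividing the steps by $R$, each term is a Riemann sum of a bounded, almost everywhere continuous function. So it converges as $R\to\infty$.

\emph{Large $m$.} Rescale space by $r$, and cut the one-loop series after a small power of $m$ terms. By \eqref{kernel} and \eqref{lclt}, $r^5J(r\,\cdot)$ is within $Cm^{-c}$ of the Lipschitz function $g$, uniformly and in $L^1$ with polynomial weights. The mesh $1/r$ is at most $m^{-1/2}$, and $\rho=m^{-3}$. Replace the factors $J$ by $g$ one at a time, and the sums by integrals. This approximates $\eps^{-2}$ times \eqref{twoloop}, with error $CT^Cm^{-c}\la x\ra^C$, by a function of $x/r$ that does not depend on $R$ or $m$. That function and its Lipschitz constant grow at most polynomially, with a factor $CT^C$.

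Finally, the formulas for $\hat\kappa_2$ and $\hat\Delta$ in Section \ref{S6} show that $\hat\psi(k/r)$ is within $Cm^{-c}$ of a fixed function for $|k|\le m^c$. The rescaled kernels $\psi$ have bounded moments of all orders. After smoothing the test function at a scale that is a small negative power of $m$, it follows that its integral against the rescaled $\psi$ converges, with error $CT^Cm^{-c}$. This defines $\zeta_T^*$ and completes the proof.\qed

\end{document}
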